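\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Zeta values of symmetric cones: rationality and $p$-adic interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lattice points of a self-dual homogeneous cone, counted by norm modulo an arithmetic group, define a zeta function. We prove that its values at non-positive integers are rational, for every such cone, every rational structure and every congruence condition. This settles a problem going back to Shintani and Satake. We also show that these values satisfy congruences of Deligne--Ribet type and are interpolated by $p$-adic meromorphic functions. The proof deforms a theta series of Thom forms to a finite sum of point masses.
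\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many Dirichlet series count the lattice points of an open cone up to the action of a discrete group. Two classical examples have rational values at non-positive integers.

The first is a partial zeta function of a totally real field, which counts totally positive numbers modulo units. Its values are rational by the theorem of Klingen and Siegel \cite{Klingen,Siegel}. Shintani \cite{Shintani76} reproved this by cutting the cone into simplicial cones, and Cassou-Nogu\`es \cite{CN} and Deligne and Ribet \cite{DR} proved the congruences that give rise to $p$-adic $L$-functions.

The second counts positive definite binary quadratic forms modulo $\mathrm{SL}_2(\Z)$. Its coefficients are the Hurwitz class numbers $H(m)$. It has no Euler product, and yet one has (see \cite{Shintani75,IS})
\begin{equation}\label{E:Hurwitz}
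\sum_{m\geq 1}\frac{H(m)}{m^{s}}\,\bigg|_{s=-k}=\frac{(-1)^k}{2}\,\zeta(-1-2k)\qquad (k\geq 1).
\end{equation}
Shintani \cite{Shintani75} discovered that the analogous values for forms in any number of variables enter the dimension formula for Siegel cusp forms.

Both cones are \emph{symmetric}, that is, homogeneous and self-dual. Satake \cite{Satake} took up the problem of the special values for an arbitrary symmetric cone; see also \cite{SO,Ibukiyama}. Here the method of simplicial cones meets two obstacles. The norm is no longer a product of linear forms, so that a simplicial cone contributes integrals with no visible reason to be rational. Moreover, in the presence of cusps the simplicial cones have edges on the boundary, where the norm vanishes. Rationality has been obtained for particular families by methods special to each, as we recall below. In this paper we prove it for all cones, together with the analogue of the Deligne--Ribet congruences.

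\subsection{A Klingen--Siegel theorem for symmetric cones}

Let $V$ be a simple Jordan algebra over $\Q$, of dimension $n$, such that $V_\R$ is formally real. Let $N:V\to\Q$ be its norm, a polynomial of degree $r$, and let $C\subset V_\R$ be the interior of the set of squares. The centre $E$ of $V$ is a totally real field. The algebra $V$ can be $E$ itself, a quadratic space over $E$ that is Lorentzian at every real place, the space of symmetric elements of a simple algebra with a positive involution, or an Albert algebra. The last two families include the symmetric matrices and the complex, quaternionic and octonionic hermitian matrices.

Let $G\subset \mathrm{GL}(V)$ be the identity component of the structure group of $V$. It is a reductive group over $\Q$ with a character $\nu$ such that $N(gx)=\nu(g)N(x)$. Let $G^+$ be the identity component of $G(\R)$ and set $G(\Q)^+=G(\Q)\cap G^+$.

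By a \emph{weight} we mean a function $\phi:V\to\C$ that is supported on a lattice and periodic under a lattice. For an arithmetic subgroup $\Gamma\subset G(\Q)^+$ that fixes $\phi$, define
\begin{equation}\label{E:zeta}
\zeta_\Gamma(\phi,s)=\sum_{x\in\Gamma\backslash (V\cap C)}\frac{\phi(x)}{|\Gamma_x|\,N(x)^{s}},\qquad \mathrm{Re}(s)\gg0,
\end{equation}
where $\Gamma_x$ is the (finite) stabiliser of $x$. Passing to a subgroup of finite index multiplies this series by the index.

\begin{theorem}\label{T:rational}
The function $\zeta_\Gamma(\phi,s)$ has a meromorphic continuation to $\C$ that is holomorphic for $\mathrm{Re}(s)<1$. If $\phi$ takes rational values, then
$$
\zeta_\Gamma(\phi,-k)\in\Q\qquad\text{for every integer }k\geq0.
$$
\end{theorem}

By linearity, $\sigma(\zeta_\Gamma(\phi,-k))=\zeta_\Gamma(\sigma\circ\phi,-k)$ for every weight $\phi$ and every $\sigma\in\mathrm{Aut}(\C)$. The theorem extends at once to products of simple algebras, since a weight on a product is a finite sum of products of weights. It thus covers every symmetric cone with a rational structure.

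\subsection{Congruences and $p$-adic zeta functions}

The numbers \eqref{E:Hurwitz} have unbounded denominators. To remove them we impose a condition at an auxiliary prime $q$. Regard a weight as a Schwartz--Bruhat function on $V\otimes\A_f$. We say that $\phi$ is \emph{smoothed at $q$} if its Fourier transform satisfies
$$
\widehat\phi(\xi)=0\quad\text{whenever}\quad N(\xi_q)=0.
$$
For $V=\Q$ an example is $1_\Z-q\cdot 1_{q\Z}$, whose zeta function is $(1-q^{1-s})\zeta(s)$.

\begin{theorem}\label{T:integral}
Let $\Gamma$ be torsion-free and let $\phi_0,\dots,\phi_{k_0}$ be $\Gamma$-invariant weights smoothed at $q$. Then the functions $\zeta_\Gamma(\phi_k,s)$ are entire. Moreover,
$$
\sum_k\phi_k(x)N(x)^k\in\Z\ \text{ for all }x\in V
\quad\Longrightarrow\quad
\sum_k\zeta_\Gamma(\phi_k,-k)\in\Z[1/q].
$$
\end{theorem}

Although \eqref{E:zeta} has in general no Euler factor at $q$, the smoothing can be undone. Over $\C$ the algebra $V$ is a product of isomorphic simple algebras. Let $r_0$ be their rank and $d_0$ their Peirce constant (so $d_0=1,2,4,8$ for the four kinds of matrices above), and set
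$$
\Sigma=\{1+jd_0/2\ :\ 0\leq j<r_0\}.
$$
Given a prime $p$, fix embeddings of $\overline\Q$ in $\C$ and $\overline\Q_p$. If $\chi$ is a character of finite order of $\Z_p^\times$, extend it by zero to $\Q_p$ and write $\zeta_\Gamma(\phi,\chi,s)=\zeta_\Gamma(\phi\cdot(\chi\circ N),s)$.

\begin{theorem}\label{T:padic}
Let $\phi$ be a weight with rational values. For infinitely many primes $q$ there are an integer $c\geq1$ and a polynomial
\begin{equation}\label{E:R}
R(X)=\prod_i(1-q^{b_i}X^{a_i}),\qquad a_i,b_i\in\Z_{\geq1},\quad b_i/a_i\in\Sigma,
\end{equation}
with the following property. For every prime $p\neq q$ there is a measure $\mu$ on $\Z_p^\times$ with values in $c^{-1}\Z_p$ such that, for all $\chi$ and all $k\geq0$,
$$
\int_{\Z_p^\times}\chi(t)\,t^k\,d\mu(t)=R\big(\chi(q)q^k\big)\,\zeta_\Gamma(\phi,\chi,-k).
$$
\end{theorem}

\begin{corollary}\label{C:padic}
Let $\phi$ be as above, let $p$ be any prime and let $\omega$ be the Teichm\"uller character. For every $\chi$ there is a $p$-adic meromorphic function $\zeta_p(\phi,\chi,s)$ of $s\in\Z_p$, with no pole outside $\Sigma$, such that
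$$
\zeta_p(\phi,\chi,-k)=\zeta_\Gamma(\phi,\chi\omega^{-k},-k)\qquad\text{for all }k\geq0.
$$
\end{corollary}

The main step is Theorem \ref{T:integral}. We write the sum of zeta values as the integral over $\Gamma\backslash C$ of a theta series of Thom forms, pulled back by a section of the tangent bundle. The smoothing provides, at each point of large norm, a fixed number $D$ of very short translations whose sum kills this theta series. We move the section by these translations, choosing them independently in many small balls that cover a shell $T\leq N\leq2T$, and average over all choices. The average vanishes identically on the shell, so we can shrink the Thom form to a Dirac mass. What remains is a finite sum. Its denominator is a bounded power of $D$, because each point lies in a bounded number of balls. Letting $T$ tend to infinity gives the theorem.

\subsection*{Relation to other works}

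The series \eqref{E:zeta} are zeta functions of prehomogeneous vector spaces, and their analytic continuation belongs to the theory of Sato and Shintani \cite{SS,Shintani75}. We reprove it along the way.

For $V=E$ our results are those of \cite{Klingen,Siegel,CN,DR}, without the additional $2$-divisibility found in \cite{DR}. Beyond that case, Kurihara \cite{Kurihara} proved rationality for anisotropic Lorentzian forms over $\Q$. For compact quotients the value at $s=0$ was studied by Ogata \cite{Ogata} and Ishida \cite{Ishida}, also for cones that are not homogeneous. For symmetric matrices over $\Q$, Ibukiyama and Saito \cite{IS} computed the zeta functions of the standard lattices explicitly and expressed their values by Bernoulli numbers, and Wakatsuki \cite{Wakatsuki} obtained rationality for more general lattices from the dimension formula for Siegel cusp forms. Explicit expressions for other zeta functions are discussed in \cite{Ibukiyama,ISeasy}, and Saito \cite{Saito} gives a general formula as a possibly infinite sum of Euler products. We know of no earlier proof of Theorem \ref{T:rational} for all cones and weights. Nor do we know of an earlier form of Theorems \ref{T:integral} and \ref{T:padic} for $r_0\geq2$, apart from what can be read from explicit evaluations such as \eqref{E:Hurwitz}. Our results concern the cone only; we do not treat the zeta functions of the indefinite orbits.

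Several of our tools are borrowed. Sums of Mathai--Quillen forms over a lattice were related to $L$-values by Bismut and Cheeger \cite{BC}. Bergeron, Charollois and Garc\'ia \cite{BCG1,BCG2} developed this method, and in \cite{BCG2} they smooth such a sum so that it decreases rapidly and then move the cycle of integration by Stokes' theorem. We use both techniques. Twisting by additive characters to obtain integrality is the device of Cassou-Nogu\`es \cite{CN}. The orbit-by-orbit argument of \S\ref{S:local} is the usual one for $p$-adic invariant distributions, as in \cite{BZ,FSato}. The new ingredient is the averaging argument of \S\ref{S:moving} and \S\ref{S:evaluation}, which requires no decomposition of the cone and no compactification.

\subsection{Notation and conventions}

We refer to \cite{FK} for Jordan algebras and to \cite{PR} for algebraic groups. We write $e$ for the unit of $V$, $P$ for the quadratic representation and $(x,y)=\mathrm{tr}(xy)$ for the trace form. An element $x\in V_\R$ has $r$ real eigenvalues. Their product is $N(x)$ and the sum of their squares is $|x|^2=(x,x)$, so that $|N(x)|\leq|x|^r$. Dual lattices $L^\vee$, adjoints $g^*$ and Fourier transforms are taken with respect to the trace form. Haar measures on totally disconnected groups are chosen so that compact open subgroups have rational volume.

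The group $G$ is stable under $g\mapsto g^*$, and $\nu(g^*)=\nu(g)$. The group $G^+$ acts transitively on $C$, and the stabiliser of $e$ is a compact group of Jordan automorphisms. Let $\widetilde G$ be the simply connected cover of the derived group of $G$. Then $\widetilde G(\R)$ is connected and has no compact factor, and
\begin{equation}\label{E:isogeny}
\mathrm{Res}_{E/\Q}\,\mathbb{G}_m\times\widetilde G\longrightarrow G
\end{equation}
is an isogeny. In particular the $\Q$-rational characters of $G$ form a group of rank one. By the theorem of Borel and Harish-Chandra, arithmetic subgroups therefore have finite covolume in $C^1=\{y\in C:N(y)=1\}$.

Throughout Sections \ref{S:forms} and \ref{S:theta} we fix a torsion-free arithmetic subgroup $\Gamma\subset G(\Q)^+$. It acts freely on $C$ and we set $M=\Gamma\backslash C$. We orient $V_\R$, and hence $C$ and $M$. Implied constants may depend on $V$, $\Gamma$ and the lattices and weights under discussion, but not on the point of $C$ or on the parameter $T$.

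\section{Differential forms on a symmetric cone}\label{S:forms}

\subsection{The invariant metric}
For $y\in C$ and $u\in V_\R$ set
\begin{equation}\label{E:metric}
|u|_y^2=-\partial_u^2\log N(y)=(P(y)^{-1}u,u).
\end{equation}
If $y=ge$ with $g\in G^+$, then $|u|_y=|g^{-1}u|$. This is a complete $G^+$-invariant Riemannian metric on $C$, and we write $\dist$ for its distance. We also use the ellipsoids
$$
B(y,t)=\{v\in V_\R:|v-y|_y\leq t\}.
$$
The following facts are checked by moving $y$ to $e$. The ellipsoid $B(y,1/2)$ is contained in $C$ and lies within distance $1$ of $y$. The form $d\log N$ has constant length. If $\dist(y,z)\leq2$, then
$$
N(z)\asymp N(y),\qquad |\cdot|_z\asymp|\cdot|_y,\qquad \dist(y,z)\asymp|z-y|_y .
$$
Finally, since $\Gamma\backslash C^1$ has finite volume and dilations are isometries,
\begin{equation}\label{E:volume}
\vol\{y\in M:T_1\leq N(y)\leq T_2\}\ll\log(T_2/T_1).
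\end{equation}

\subsection{Lattice points}
Let $\Lambda$ be the intersection of $C$ with a $\Gamma$-stable lattice of $V$. The injectivity radius of $M$ tends to zero in the cusps. Near $\Lambda$, however, it is bounded below by a power of the norm.

\begin{lemma}\label{L:lattice}
\begin{enumerate}
\item The number of $\Gamma$-orbits in $\Lambda$ of norm at most $T$ is $O(T^{n+1})$.
\item Suppose that $\dist(y,\Lambda)\leq1$. Then $N(y)\gg1$, and there are $O(N(y)^n)$ points of $\Lambda$ within distance $2$ of $y$.
\item For such $y$ we have $\dist(y,\gamma y)\gg N(y)^{-n}$ for all $\gamma\in\Gamma-\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The positive values of a rational polynomial on a lattice are bounded away from zero. This applies to $N(v)$ and, by \eqref{E:metric}, to $N(v)^2|v'-v|_v^2$. Hence for distinct $v,v'\in\Lambda$ we have
$$
N(v)\gg1,\qquad \dist(v,v')\gg N(v)^{-1}.
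$$
For a small constant $c_0$, the balls of radius $c_0/T$ around the points of $\Lambda$ of norm at most $T$ are therefore disjoint. Comparing volumes in $M$ and using \eqref{E:volume} gives (1). Comparing volumes in a ball of radius $3$ around $y$ gives (2).

For (3), let $\delta=\dist(y,\gamma y)$ and pick $v\in\Lambda$ with $\dist(y,v)\leq1$. The points $\gamma^jv$ with $0\leq j\leq1/\delta$ are distinct and lie within distance $2$ of $y$. So $1/\delta\ll N(y)^n$ by (2).
\end{proof}

In particular \eqref{E:zeta} converges for $\mathrm{Re}(s)\gg0$. Define
$$
M_\Lambda=\Gamma\backslash\{y\in C:B(y,1/4)\cap\Lambda\neq\emptyset\}.
$$
By Lemma \ref{L:lattice} (1), the set $M_\Lambda\cap\{N\leq T\}$ is compact for every $T$.

\subsection{The Thom form}
The tangent bundle of $C$ is $C\times V_\R$, with coordinates $(y,u)$. To an oriented Euclidean bundle with a metric connection, Mathai and Quillen \cite{MQ} attach a canonical Thom form with Gaussian decay in the fibres. We apply this to the Levi-Civita connection and pull back by $u\mapsto u/(1-64|u|_y^2)^{1/2}$. After extending by zero we obtain a smooth $n$-form $U=U(y,u)$ on $C\times V_\R$ that is closed, is $G^+$-invariant, is supported in $|u|_y\leq1/8$ and has integral $1$ on each fibre.

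We denote pull-backs by substitution. Thus $U(y,\sigma(y))$ is the pull-back of $U$ by the section $\sigma$.

\begin{lemma}\label{L:Thom}
Let $v\in C$, let $Y:C\to V_\R$ be smooth with $|Y(y)|_y\leq1/8$, and put $\Phi(y)=y+Y(y)$. Let $W$ be a continuous function on $C$, and suppose that $d\Phi$ is invertible at each point of $\Phi^{-1}(v)$ in the support of $W$. Then
$$
\lim_{\epsilon\to0^+}\int_CW(y)\,U\Big(y,\frac{\Phi(y)-v}{\epsilon}\Big)=\sum_{y\in\Phi^{-1}(v)}W(y)\sign\det d\Phi(y).
$$
\end{lemma}

\begin{proof}
For $\epsilon\leq1$ the integrand is supported in the compact set $\{y:|v-y|_y\leq1/4\}$. As $\epsilon\to0$ its support shrinks to the finitely many points of $\Phi^{-1}(v)$ in the support of $W$. Near such a point $y_0$ take $u=(\Phi(y)-v)/\epsilon$ as a coordinate. We then integrate $WU$ over the graph $u\mapsto(\Phi^{-1}(v+\epsilon u),u)$, with the orientation sign $\sign\det d\Phi(y_0)$. On compact sets this graph converges in the $C^1$ topology to the fibre over $y_0$.
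\end{proof}

For $0<\epsilon\leq1$ define the entire function $\kappa_\epsilon(s)=\int_CN(y)^{-s}U(y,(y-e)/\epsilon)$. Since $U$ is invariant,
\begin{equation}\label{E:Mellin}
\int_CN(y)^{-s}\,U\Big(y,\frac{y-v}{\epsilon}\Big)=\kappa_\epsilon(s)\,N(v)^{-s}\qquad(v\in C).
\end{equation}
By Lemma \ref{L:Thom}, $\kappa_\epsilon(s)\to1$ as $\epsilon\to0$, for every $s$. By Stokes' theorem $\kappa_\epsilon(0)$ does not depend on $\epsilon$. Hence $\kappa_\epsilon(0)=1$.

\section{Theta forms and integrality}\label{S:theta}

This section is devoted to the proof of Theorem \ref{T:integral}. Fix $\Gamma$-invariant weights $\phi_0,\dots,\phi_{k_0}$ smoothed at $q$, and set
$$
f=\sum_k\phi_kN^k,\qquad Z(s)=\sum_{v\in\Gamma\backslash(V\cap C)}f(v)N(v)^{-s}=\sum_k\zeta_\Gamma(\phi_k,s-k).
$$
We extend $f$ by zero to $V_\R$, and we choose the lattice that defines $\Lambda$ to contain the support of $f$. The hypothesis that $f$ takes integer values is used only in \S\ref{S:evaluation}.

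\subsection{Short translations}

\begin{lemma}\label{L:short}
There is a power $D$ of $q$ with the following property. For every $y\in C$ there are vectors $w_1,\dots,w_D\in V$, not necessarily distinct, such that $|w_\alpha|_y\ll N(y)^{-1/r}$ and
\begin{equation}\label{E:kill}
\sum_{\alpha=1}^Df(v+w_\alpha)=0\qquad\text{for all }v\in V_\R.
\end{equation}
\end{lemma}

\begin{proof}
The union of the supports of the $\widehat\phi_k$ is compact, and $N$ does not vanish on its projection to $V\otimes\Q_q$. Choose a lattice $L$ such that $L^\vee$ is sufficiently small at $q$ and sufficiently large away from $q$. The supports are then covered by finitely many disjoint cosets $\xi+L^\vee\otimes\widehat\Z$, where $\xi\in q^{-m}L^\vee$ for a fixed $m$ and $N$ has no zero on $\xi+L^\vee$. Cutting $\widehat\phi_k$ along these cosets, we obtain a decomposition
$$
\phi_k=\sum_\xi\phi_{k,\xi},\qquad \phi_{k,\xi}(v+w)=e^{2\pi i(\xi,w)}\phi_{k,\xi}(v)\quad(w\in L).
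$$

Fix $\xi$ and write $y=ge$ with $g\in G^+$. We claim that there is $w_\xi\in L$ such that
\begin{equation}\label{E:good}
(\xi,w_\xi)\notin\Z,\qquad |w_\xi|_y\ll N(y)^{-1/r}.
\end{equation}
The norm dual to $|\cdot|_y$ is $\eta\mapsto|g^*\eta|$. On $\xi+L^\vee$ we have $|N|\gg1$, and hence
\begin{equation}\label{E:long}
|g^*\eta|\geq|N(g^*\eta)|^{1/r}=|N(y)N(\eta)|^{1/r}\gg N(y)^{1/r}\qquad(\eta\in\xi+L^\vee).
\end{equation}
By Hermite's inequality $L$ has a basis $u_1,\dots,u_n$ such that $\prod_j|u_j|_y$ is at most a constant, depending only on $n$, times the covolume of $L$ for $|\cdot|_y$. The dual basis $u_j^\vee$ then satisfies $|g^*u_j^\vee|\ll|u_j|_y^{-1}$. Apply \eqref{E:long} to $\eta=\sum_j\{(\xi,u_j)\}u_j^\vee$, where the braces denote the fractional part. We find that one of the $u_j$ satisfies \eqref{E:good}.

Let $\tau_\xi$ be translation by $w_\xi$ and let $z=e^{2\pi i(\xi,w_\xi)}$, so that $z\neq1$ and $z^{q^m}=1$. For a polynomial $Q$ we have $(\tau_\xi-z)(\phi_{k,\xi}Q)=z\,\phi_{k,\xi}\cdot(\tau_\xi Q-Q)$. Hence $(\tau_\xi-z)^{rk_0+1}$ kills $\phi_{k,\xi}N^k$ for all $k\leq k_0$. As $X-z$ divides $1+X+\dots+X^{q^m-1}$, the operator
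$$
\prod_\xi\big(1+\tau_\xi+\dots+\tau_\xi^{q^m-1}\big)^{rk_0+1}
$$
kills $f$. It is a sum of $D$ translations, where $D$ is a power of $q$ independent of $y$, and each of these is by a sum of boundedly many $w_\xi$.
\end{proof}

\begin{lemma}\label{L:decay}
Let $j\geq0$ and let $F$ be a smooth function on $V_\R$ supported in $B(y,1/4)$. Suppose that its derivatives of order at most $j$, measured with $|\cdot|_y$, are bounded by $1$. Then
$$
\sum_{v\in V}f(v)F(v)\ll_jN(y)^{n+k_0-j/r}.
$$
\end{lemma}

\begin{proof}
If $B(y,1/4)$ does not meet $\Lambda$, the sum is zero. Otherwise Lemma \ref{L:lattice} (2) applies, and the estimate is trivial unless $N(y)$ is large in terms of $j$. Put $(AF)(v)=D^{-1}\sum_\alpha F(v-w_\alpha)$. By \eqref{E:kill}, the sum of $f\cdot AF'$ over $V$ vanishes for every compactly supported $F'$. Therefore
$$
\sum_vf(v)F(v)=\sum_vf(v)\,\big((1-A)^jF\big)(v).
$$
The function $(1-A)^jF$ is $O_j(N(y)^{-j/r})$, and for large $N(y)$ it is supported in $B(y,1/2)$. In that ellipsoid $f$ is $O(N(y)^{k_0})$ and is non-zero at $O(N(y)^n)$ points.
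\end{proof}

\subsection{The theta form}
On $C\times V_\R\times(0,1]$ consider the locally finite sum
$$
\Theta(y,z,\epsilon)=\sum_{v\in V}f(v)\,U\Big(y,\frac{z-v}{\epsilon}\Big).
$$
It is a closed $\Gamma$-invariant $n$-form. If $w_1,\dots,w_D$ are any vectors that satisfy \eqref{E:kill}, then a change of the summation variable gives the identity of forms
\begin{equation}\label{E:killTheta}
\sum_{\alpha=1}^D\Theta(y,z+w_\alpha,\epsilon)=0.
\end{equation}

We will pull $\Theta$ back only from the region $|z-y|_y\leq1/8$. There the terms that contribute have $v\in B(y,1/4)$, so $\Theta$ vanishes unless $y$ lies above $M_\Lambda$. In this region, with $\epsilon$ fixed and tangent vectors measured with $|\cdot|_y$, we have
\begin{equation}\label{E:rapid}
|\Theta(y,z,\epsilon)|\ll_{\epsilon,\ell}N(y)^{-\ell}\qquad\text{for every }\ell\geq0.
\end{equation}
Indeed, the value of $U(y,(z-v)/\epsilon)$ on $n$ given unit vectors is a function of $v$ supported in $B(y,1/4)$. Moving $y$ to $e$ shows that its derivatives are bounded uniformly in $y$ and $z$, so Lemma \ref{L:decay} applies.

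We identify vector fields on $M$ with $\Gamma$-equivariant maps $Y:C\to V_\R$. If $|Y|\leq1/8$ and $\epsilon$ is fixed, we obtain an $n$-form
$$
\theta_\epsilon(Y)=\Theta(y,y+Y(y),\epsilon)
$$
on $M$, supported in $M_\Lambda$.

\begin{proposition}\label{P:unfold}
The function $Z(s)$ is entire, and $Z(0)=\int_M\theta_1(0)$.
\end{proposition}

\begin{proof}
For $\mathrm{Re}(s)\gg0$, unfolding and \eqref{E:Mellin} give
$$
\int_MN^{-s}\,\theta_\epsilon(0)=\kappa_\epsilon(s)Z(s).
$$
The left-hand side is entire by \eqref{E:volume} and \eqref{E:rapid}, since $N\gg1$ on $M_\Lambda$. For any given $s$ we have $\kappa_\epsilon(s)\neq0$ when $\epsilon$ is small, and $\kappa_1(0)=1$.
\end{proof}

Applied to a single weight, this proves the first assertion of Theorem \ref{T:integral}.

\subsection{Moving the section}\label{S:moving}
Fix a smooth function $\beta:\R\to[0,1]$ that is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For large $T$ put
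$$
W=\beta(N/T),\qquad S=\{y\in M_\Lambda:T\leq N(y)\leq2T\}.
$$
The set $S$ is compact, its volume is $O(1)$, and $|dW|\ll1$.

Let $\delta=c_1T^{-n}$. By Lemma \ref{L:lattice} (3) we can choose the constant $c_1>0$ so that every ball of radius $2\delta$ in $M$ with centre in $S$ is the diffeomorphic image of a ball of radius $2\delta$ in $C$. Let $y_1,\dots,y_I$ be a maximal subset of $S$ with mutual distances at least $\delta$. The open balls of radius $\delta$ around the $y_i$ cover $S$. Furthermore:
\begin{equation}\label{E:overlap}
\text{each point of $M$ is within distance $2\delta$ of at most $m_0$ of the $y_i$,}
\end{equation}
where $m_0$ depends only on $C$. To see this, lift the point to $C$ and lift those $y_i$ to the ball of radius $2\delta$ around it. The lifts are $\delta$-separated, and a comparison of volumes bounds their number.

Choose smooth functions $\rho_i:M\to[0,1]$ with $|d\rho_i|\ll\delta^{-1}$, equal to $1$ on the ball of radius $\delta$ around $y_i$ and supported in the open ball of radius $2\delta$. Lift $y_i$ to $C$, and let $w_{i,1},\dots,w_{i,D}$ be the vectors that Lemma \ref{L:short} attaches to this lift. We view them as constant vector fields on the lifted ball. Then each $\rho_iw_{i,\alpha}$ is a vector field on $M$. For $\underline\alpha=(\alpha_1,\dots,\alpha_I)\in\{1,\dots,D\}^I$ define
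$$
Y_{\underline\alpha}=Y_0+\sum_{i=1}^I\rho_i\,w_{i,\alpha_i},\qquad \Phi_{\underline\alpha}(y)=y+Y_{\underline\alpha}(y).
$$

Here $Y_0$ is a vector field independent of $\underline\alpha$, with $|Y_0|\leq1/16$ and $|dY_0|\leq1$, whose only purpose is transversality. We require that, for all $\underline\alpha$,
\begin{equation}\label{E:transverse}
d\Phi_{\underline\alpha}(y)\text{ is invertible whenever }\Phi_{\underline\alpha}(y)\in\Lambda\text{ and }N(y)\leq2T.
\end{equation}
Whatever the choice of $Y_0$, it follows from \eqref{E:overlap} and $|w_{i,\alpha}|\ll T^{-1/r}$ that for large $T$
\begin{equation}\label{E:size}
|Y_{\underline\alpha}|\leq1/8,\qquad |dY_{\underline\alpha}|\ll T^n,
\end{equation}
where $dY$ is the derivative of the map $Y:C\to V_\R$. In particular the points $y$ in \eqref{E:transverse} lie above the compact set $M_\Lambda\cap\{N\leq2T\}$. Take finitely many compactly supported vector fields that span the tangent space at every point of this set. By the parametric transversality theorem, almost every small linear combination $Y_0$ of them satisfies \eqref{E:transverse}.

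\begin{lemma}\label{L:move}
We have $\int_MW\theta_1(Y_{\underline\alpha})=Z(0)+O(T^{-1})$, uniformly in $\underline\alpha$.
\end{lemma}

\begin{proof}
The form $\Psi=\Theta(y,y+tY_{\underline\alpha}(y),1)$ on $M\times[0,1]$ is closed, and $W\Psi$ has compact support. By Stokes' theorem,
$$
\int_MW\theta_1(Y_{\underline\alpha})-\int_MW\theta_1(0)=\pm\int_{S\times[0,1]}dW\wedge\Psi.
$$
By \eqref{E:rapid} and \eqref{E:size}, the right-hand side is $O_\ell(T^{n^2-\ell})$ for every $\ell$. By Proposition \ref{P:unfold}, \eqref{E:volume} and \eqref{E:rapid}, we also have $\int_MW\theta_1(0)=Z(0)+O(T^{-1})$.
\end{proof}

The next lemma has no error term.

\begin{lemma}\label{L:shrink}
The average $J=D^{-I}\sum_{\underline\alpha}\int_MW\theta_\epsilon(Y_{\underline\alpha})$ is independent of $\epsilon\in(0,1]$.
\end{lemma}

\begin{proof}
Consider the closed form $\Psi=\sum_{\underline\alpha}\Theta(y,\Phi_{\underline\alpha}(y),\epsilon)$ on $M\times(0,1]$. On the lifted ball of radius $\delta$ around $y_i$ we have
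\begin{equation}\label{E:split}
\Phi_{\underline\alpha}=\Phi'+w_{i,\alpha_i},\qquad\text{with $\Phi'$ independent of $\alpha_i$.}
\end{equation}
Summing over $\alpha_i$ first and using \eqref{E:killTheta}, we see that $\Psi$ vanishes over this ball. So $\Psi$ vanishes over $S$. It also vanishes over the complement of $M_\Lambda$, and hence $d(W\Psi)=dW\wedge\Psi=0$. Since $W\Psi$ is supported over a compact subset of $M$, Stokes' theorem gives the result.
\end{proof}

\subsection{Evaluation}\label{S:evaluation}
Assume now that $f$ takes integer values. For $y\in M$ with $N(y)\leq2T$ define
$$
m_{\underline\alpha}(y)=f(\Phi_{\underline\alpha}(y))\,\sign\det d\Phi_{\underline\alpha}(y)\in\Z,\qquad m(y)=D^{-I}\sum_{\underline\alpha}m_{\underline\alpha}(y).
$$
These numbers do not depend on the lift of $y$ to $C$. Unfolding gives
$$
\int_MW\theta_\epsilon(Y_{\underline\alpha})=\sum_{v\in\Gamma\backslash\Lambda}f(v)\int_CW(y)\,U\Big(y,\frac{\Phi_{\underline\alpha}(y)-v}{\epsilon}\Big),
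$$
where only the finitely many orbits with $N(v)\ll T$ contribute. Let $\epsilon$ tend to $0$. By Lemma \ref{L:Thom} and \eqref{E:transverse} we obtain the finite sum
$$
J=\sum_{y\in M,\ N(y)\leq 2T}W(y)\,m(y).
$$

If $y\notin M_\Lambda$, then $m(y)=0$. If $y\in S$, then \eqref{E:split} holds near $y$ for some $i$. The derivative $d\Phi_{\underline\alpha}(y)$ is then independent of $\alpha_i$, and \eqref{E:kill} shows that again $m(y)=0$. Thus only points with $N(y)<T$ contribute, and at these points $W(y)=1$.

By \eqref{E:overlap}, for a given $y$ the integer $m_{\underline\alpha}(y)$ depends on at most $m_0$ of the indices $\alpha_i$. Its average $m(y)$ therefore belongs to $D^{-m_0}\Z$, and so does $J$. On the other hand, Lemmas \ref{L:move} and \ref{L:shrink} give $J=Z(0)+O(T^{-1})$. As $D$ and $m_0$ are independent of $T$, and $D^{-m_0}\Z$ is closed in $\C$, we conclude that
$$
\sum_k\zeta_\Gamma(\phi_k,-k)=Z(0)\in D^{-m_0}\Z\subset\Z[1/q].
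$$
This proves Theorem \ref{T:integral}. \qed

\section{Special values and $p$-adic interpolation}

We now reduce an arbitrary weight to smoothed ones. Fix a non-zero weight $\phi$ with rational values.

\subsection{Equivariance}
Scale the invariant measure on $C^1$ so that one arithmetic subgroup of $G(\Q)^+$, and hence every one, has rational covolume. For a weight $\phi'$ fixed by $\Gamma$ put
$$
\zeta(\phi',s)=\vol(\Gamma\backslash C^1)^{-1}\,\zeta_\Gamma(\phi',s).
$$
This Dirichlet series does not depend on $\Gamma$, is linear in $\phi'$, and has rational coefficients when $\phi'$ has rational values. Write $g\phi'=\phi'\circ g^{-1}$. Since $\Gamma$ and $g\Gamma g^{-1}$ have the same covolume,
\begin{equation}\label{E:equiv}
\zeta(g\phi',s)=\nu(g)^{-s}\zeta(\phi',s)\qquad(g\in G(\Q)^+).
\end{equation}

Let $\mathcal O$ be the ring of integers of $E$. Choose an integer $m\geq1$ such that $\phi$ is fixed by the units of $\mathcal O\otimes\widehat\Z$ that are congruent to $1$ modulo $m$. Write $V_q=V\otimes\Q_q$, and similarly $E_q$ and $\mathcal O_q$. We call a prime $q\nmid m$ \emph{admissible} if
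\begin{itemize}
\item $\phi=\phi_q\otimes\phi^q$, where $\phi_q$ is the characteristic function of an $\mathcal O_q$-lattice in $V_q$;
\item each prime of $E$ above $q$ has a totally positive generator $\varpi\equiv1\pmod m$.
\end{itemize}
The first condition holds for almost all $q$. The second holds when $q$ splits completely in the narrow ray class field of $E$ modulo $m$. So there are infinitely many admissible primes, and we fix one.

Let $H\subset G(\Q_q)$ be the image of $E_q^\times\times\widetilde G(\Q_q)$ under \eqref{E:isogeny}. It is an open subgroup of finite index, and it is stable under $h\mapsto h^*$. For $h\in H$ put $a(h)=\ord_q\nu(h)$. For $\psi\in C_c^\infty(V_q)$ let $\psi^\natural$ be its average over $\mathcal O_q^\times$, and define
$$
\mathcal Z(\psi,s)=\zeta(\psi^\natural\otimes\phi^q,s).
$$
Thus $\mathcal Z(\phi_q,s)=\zeta(\phi,s)$.

\begin{lemma}\label{L:equiv}
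For $h\in H$ we have $\mathcal Z(h\psi,s)=q^{-a(h)s}\mathcal Z(\psi,s)$.
\end{lemma}

\begin{proof}
As $E_q^\times$ is central, we have $(h\psi)^\natural=h\psi^\natural$. It suffices to treat generators of $H$. The case $h\in\mathcal O_q^\times$ is clear. If $h$ is one of the elements $\varpi$, apply \eqref{E:equiv} to $g=\varpi$, which fixes $\phi^q$ and for which $\nu(g)$ is a power of $q$. If $h$ comes from $\widetilde G(\Q_q)$, strong approximation \cite[Theorem 7.12]{PR} gives $g\in\widetilde G(\Q)$ with $g\psi^\natural=h\psi^\natural$ and $g\phi^q=\phi^q$. Its image lies in $G(\Q)^+$ and has $\nu(g)=1$, so \eqref{E:equiv} applies again.
\end{proof}

\subsection{The singular orbits}\label{S:local}
Let $\mathcal N=\{\xi\in V_q:N(\xi)=0\}$ and let $\mathfrak g$ be the Lie algebra of $G$. Over an algebraic closure, each element of $V$ is $G$-conjugate to an idempotent, and there are finitely many orbits, classified by the ranks of the components in the simple factors. By the finiteness of Galois cohomology over local fields \cite[\S6.4]{PR}, $\mathcal N$ is a finite union of $H$-orbits. Each of them is open in the set of $\Q_q$-points of its geometric orbit.

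\begin{lemma}\label{L:cochar}
Every $\xi\in\mathcal N$ is fixed by some $h\in H$ for which the integers
$$
a=a(h),\qquad b=\ord_q\det(h\mid V_q/\mathfrak g\xi)
$$
are positive and satisfy $b/a\in\Sigma$.
\end{lemma}

\begin{proof}
First work over $\overline\Q_q$, where we may take $\xi$ to be an idempotent different from $e$. Write $V(\xi,\lambda)$, with $\lambda=1,\frac12,0$, for its Peirce spaces. The algebra $\mathfrak g$ is spanned by multiplications and derivations, and a derivation sends $\xi$ into $V(\xi,\frac12)$. Hence $\mathfrak g\xi=V(\xi,1)\oplus V(\xi,\frac12)$.

Let $e'$ be a non-zero component of $e-\xi$ in one of the simple factors, and let $j+1$ be its rank, so that $0\leq j<r_0$. The cocharacter $t\mapsto P(e-e'+te')$ of $G$ acts by $t^2$, $t$ and $1$ on $V(e',1)$, $V(e',\frac12)$ and $V(e',0)$. It fixes $\xi$, and its composite with $\nu$ is $t^{2(j+1)}$. Its determinant on $V/\mathfrak g\xi\simeq V(\xi,0)$ is $t^{2\dim V(e',1)}$, and $\dim V(e',1)=(j+1)(1+jd_0/2)$.

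Now return to the given $\xi$. We have found a geometric cocharacter of its stabiliser $G_\xi$ whose pairings with $\nu$ and with $\det(\,\cdot\mid V/\mathfrak g\xi)$ are positive and in the required ratio. Conjugate it into a maximal torus of $G_\xi$ defined over $\Q_q$, and take the sum of its Galois conjugates. Both characters are defined over $\Q_q$, so both pairings are multiplied by the same positive integer. Evaluate the resulting cocharacter at $q$, and let $h$ be a positive power of this element that lies in $H$.
\end{proof}

Let $\Omega=\Q(\mu_{q^\infty})$, and let $\mathcal R$ be the ring obtained from $\Omega[X,X^{-1}]$ by inverting all polynomials of the form \eqref{E:R}.

\begin{lemma}\label{L:local}
Every element of $C_c^\infty(V_q,\mathcal R)$ is the sum of a function whose Fourier transform vanishes on $\mathcal N$ and of finitely many functions $h\psi-X^{a(h)}\psi$, with $h\in H$ and $\psi\in C_c^\infty(V_q,\mathcal R)$.
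\end{lemma}

\begin{proof}
The Fourier transform of $h\psi$ is $|\det h|_q\,\widehat\psi\circ h^*$. So it suffices to show that every element of $C_c^\infty(\mathcal N,\mathcal R)$ is zero modulo the relations
\begin{equation}\label{E:relation}
|\det h|_q\;\psi\circ h\equiv X^{a(h)}\psi\qquad(h\in H).
\end{equation}
The set $\mathcal N$ has a finite filtration by closed $H$-stable subsets whose successive differences are single orbits. Since taking coinvariants is right exact, we may replace $\mathcal N$ by one orbit $H\xi\simeq H/H_\xi$.

For a compact open subgroup $K\subset H$ put
$$
\psi_K=\frac{\vol(K\cap H_\xi)}{\vol(K)}\,1_{K\xi},
$$
using left Haar measures on $H_\xi$ and $H$. The translates of these functions span $C_c^\infty(H\xi,\mathcal R)$. If $K'$ is an open normal subgroup of $K$, then $K\xi$ is the disjoint union of $[K:K']/[K\cap H_\xi:K'\cap H_\xi]$ translates of $K'\xi$ by elements of $K$. The factors in \eqref{E:relation} are trivial on $K$, so $\psi_K\equiv\psi_{K'}$. Every open subgroup of $K$ contains an open normal one. It follows that all the $\psi_K$ have the same class, and that this class generates the coinvariants.

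Take $h$ as in Lemma \ref{L:cochar}. Conjugation by $h$ scales the two Haar measures by the absolute values of its determinants on $\mathfrak g$ and on $\mathfrak g_\xi$. Since $\mathfrak g/\mathfrak g_\xi\simeq\mathfrak g\xi$, we get
$$
\psi_{h^{-1}Kh}=|\det(h\mid\mathfrak g\xi)|_q\;\psi_K\circ h.
$$
Relation \eqref{E:relation} now reads $q^{-b}\psi_K\equiv X^a\psi_K$. As $1-q^bX^a$ is a unit of $\mathcal R$, we have $\psi_K\equiv0$.
\end{proof}

\subsection{Removing the smoothing}

\begin{proposition}\label{P:unsmooth}
There are a polynomial $R$ of the form \eqref{E:R} and finitely many weights $\phi^{(j)}$, $j\in\Z$, with rational values and smoothed at $q$, such that
\begin{equation}\label{E:unsmooth}
R(q^{-s})\,\zeta(\phi,s)=\sum_jq^{-js}\,\zeta(\phi^{(j)},s)\qquad(\mathrm{Re}(s)\gg0).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:local} to $\phi_q$ and clear denominators. We obtain
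$$
R(X)\phi_q=\sum_jX^j\psi_j+\sum_iX^{j_i}\big(h_i\psi_i'-X^{a(h_i)}\psi_i'\big),
$$
where $\psi_j$ and $\psi_i'$ take values in $\Omega$ and each $\widehat\psi_j$ vanishes on $\mathcal N$. Set $X=q^{-s}$ and apply $\mathcal Z(\cdot,s)$. The second sum disappears by Lemma \ref{L:equiv}. This gives \eqref{E:unsmooth} with $\phi^{(j)}=\psi_j^\natural\otimes\phi^q$, and these weights are smoothed at $q$.

For $\sigma\in\mathrm{Gal}(\Omega/\Q)$, the Fourier transform of $\sigma\circ\psi_j$ is $\xi\mapsto\sigma(\widehat\psi_j(u\xi))$ for some $u\in\Z_q^\times$. So the Galois conjugates of $\phi^{(j)}$ are smoothed at $q$ as well. Now \eqref{E:unsmooth} is an identity of Dirichlet series whose left-hand side has rational coefficients. It therefore remains true when each $\phi^{(j)}$ is replaced by the mean of its conjugates.
\end{proof}

Let $\Gamma$ be an arithmetic subgroup of $G(\Q)^+$ that fixes $\phi$, and let $\Gamma'$ be a torsion-free one that fixes all the $\phi^{(j)}$. After multiplying the $\phi^{(j)}$ by a rational number, we can rewrite \eqref{E:unsmooth} as
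\begin{equation}\label{E:final}
R(q^{-s})\,\zeta_\Gamma(\phi,s)=\sum_jq^{-js}\,\zeta_{\Gamma'}(\phi^{(j)},s).
\end{equation}
Let $c\geq1$ be an integer such that all the $c\,\phi^{(j)}$ take integer values.

\begin{proof}[Proof of Theorem \ref{T:rational}]
By linearity we may assume that $\phi$ has rational values. The right-hand side of \eqref{E:final} is entire by Theorem \ref{T:integral}. The zeros of $R(q^{-s})$ have real part in $\Sigma\subset[1,\infty)$, which gives the first assertion. For $k\geq0$, some non-zero integer multiple of $\phi^{(j)}N^k$ takes integer values. Hence $\zeta_{\Gamma'}(\phi^{(j)},-k)$ is rational, again by Theorem \ref{T:integral}. Since $R(q^k)$ is a non-zero integer, $\zeta_\Gamma(\phi,-k)$ is rational.
\end{proof}

\subsection{The $p$-adic measure}

\begin{proof}[Proof of Theorem \ref{T:padic}]
Let $p\neq q$. Let $\mathcal P$ be the $\Q$-vector space of functions on $\Z_p^\times$ of the form $F(t)=\sum_k\varepsilon_k(t)t^k$, where the sum is finite and the $\varepsilon_k$ are locally constant with rational values. The $\varepsilon_k$ are determined by $F$, and we extend them by zero to $\Q_p$. The function $\varepsilon_k\circ N$ on $V\otimes\A_f$ depends only on the component at $p$. So $\phi^{(j)}\cdot(\varepsilon_k\circ N)$ is a $\Gamma'$-invariant weight smoothed at $q$, and we can define
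$$
\mu_j(F)=\sum_k\zeta_{\Gamma'}\big(\phi^{(j)}\cdot(\varepsilon_k\circ N),-k\big)\in\Q.
$$

Suppose that $F$ takes values in $\Z_p$. The values of $c\,\phi^{(j)}\cdot(F\circ N)$ on $V$ are then $p$-integral rational numbers with bounded denominators. Multiplying by an integer prime to $p$ and applying Theorem \ref{T:integral}, we find that $c\,\mu_j(F)\in\Z_p$. Since $\mathcal P$ is dense in the space of continuous functions $\Z_p^\times\to\Q_p$, the functional $\mu_j$ extends to a measure with values in $c^{-1}\Z_p$. By linearity,
$$
\int\chi(t)t^k\,d\mu_j(t)=\zeta_{\Gamma'}(\phi^{(j)},\chi,-k).
$$

On both sides of \eqref{E:final}, multiply the coefficient of $t^{-s}$ by $\chi(t)$ for each $t\in\Q_{>0}$. This gives
$$
R(\chi(q)q^{-s})\,\zeta_\Gamma(\phi,\chi,s)=\sum_j\chi(q)^jq^{-js}\,\zeta_{\Gamma'}(\phi^{(j)},\chi,s).
$$
Setting $s=-k$, we see that the measure defined by $\int F\,d\mu=\sum_j\int F(q^jt)\,d\mu_j(t)$ has the required moments.
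\end{proof}

\begin{proof}[Proof of Corollary \ref{C:padic}]
Choose an admissible prime $q\neq p$. Write $t=\omega(t)\langle t\rangle$ with $\langle t\rangle\in1+2p\Z_p$, and put
$$
\zeta_p(\phi,\chi,s)=R\big(\chi(q)\langle q\rangle^{-s}\big)^{-1}\int_{\Z_p^\times}\chi(t)\langle t\rangle^{-s}\,d\mu(t).
$$
The integral is analytic in $s$. Each factor of the denominator has the form $1-\omega(q)^b\chi(q)^a\langle q\rangle^{b-as}$. The group $1+2p\Z_p$ is torsion-free and $\langle q\rangle\neq1$, so this factor can vanish on $\Z_p$ only at $s=b/a\in\Sigma$. The interpolation property is Theorem \ref{T:padic} for the character $\chi\omega^{-k}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCG1} N. Bergeron, P. Charollois and L. E. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\mathrm{GL}_N(\mathbf Z)$}, Jpn. J. Math. 15 (2020).

\bibitem{BCG2} N. Bergeron, P. Charollois and L. E. Garc\'ia, \emph{Eisenstein cohomology classes for $\mathrm{GL}_N$ over imaginary quadratic fields}, J. Reine Angew. Math. 797 (2023).

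\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\mathrm{GL}(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem{BC} J.-M. Bismut and J. Cheeger, \emph{Transgressed Euler classes of $\mathrm{SL}(2n,\mathbf Z)$ vector bundles, adiabatic limits of eta invariants and special values of $L$-functions}, Ann. Sci. \'Ecole Norm. Sup. (4) 25 (1992).

\bibitem{CN} P. Cassou-Nogu\`es, \emph{Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques}, Invent. Math. 51 (1979).

\bibitem{DR} P. Deligne and K. A. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{Ibukiyama} T. Ibukiyama, \emph{On dimensions of automorphic forms and zeta functions of prehomogeneous vector space}, RIMS K\^oky\^uroku 924 (1995).

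\bibitem{IS} T. Ibukiyama and H. Saito, \emph{On zeta functions associated to symmetric matrices}, I, Amer. J. Math. 117 (1995); II, Nagoya Math. J. 208 (2012).

\bibitem{ISeasy} T. Ibukiyama and H. Saito, \emph{On ``easy'' zeta functions}, Sugaku Expositions 14 (2001), 191--204.

\bibitem{Ishida} M.-N. Ishida, \emph{$T$-complexes and Ogata's zeta zero values}, Adv. Stud. Pure Math. 15 (1989).

\bibitem{Klingen} H. Klingen, \emph{\"Uber die Werte der Dedekindschen Zetafunktion}, Math. Ann. 145 (1962).

\bibitem{Kurihara} A. Kurihara, \emph{On the values at non-positive integers of Siegel's zeta functions of $\mathbf Q$-anisotropic quadratic forms with signature $(1,n-1)$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\bibitem{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).

\bibitem{Ogata} S. Ogata, \emph{Special values of zeta functions associated to cusp singularities}, T\^ohoku Math. J. 37 (1985).

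\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Saito} H. Saito, \emph{Explicit form of the zeta functions of prehomogeneous vector spaces}, Math. Ann. 315 (1999), 587--615.

\bibitem{Satake} I. Satake, \emph{Special values of zeta functions associated with self dual homogeneous cones}, in Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem{SO} I. Satake and S. Ogata, \emph{Zeta functions associated to cones and their special values}, Adv. Stud. Pure Math. 15 (1989).

\bibitem{FSato} F. Sato, \emph{On functional equations of zeta distributions}, Adv. Stud. Pure Math. 15 (1989).

\bibitem{SS} M. Sato and T. Shintani, \emph{On zeta functions associated with prehomogeneous vector spaces}, Ann. of Math. (2) 100 (1974), 131--170.

\bibitem{Shintani75} T. Shintani, \emph{On zeta-functions associated with the vector space of quadratic forms}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 22 (1975).

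\bibitem{Shintani76} T. Shintani, \emph{On evaluation of zeta functions of totally real algebraic number fields at non-positive integers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976).

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber die Fourierschen Koeffizienten von Modulformen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1970).

\bibitem{Wakatsuki} S. Wakatsuki, \emph{The dimensions of spaces of Siegel cusp forms of general degree}, Adv. Math. 340 (2018).

\end{thebibliography}

\end{document}
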